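\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}
\newtheorem*{restated}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hd}{\hat{d}}

\title[Groups with multiple context-free word problem]{The virtually torsion-free groups whose word problem is multiple context-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

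\begin{abstract}
Ho showed that the word problem of $\Z^n$ is a multiple context-free language, and asked which groups share this property. We answer the question for all virtually torsion-free groups, and hence for all finitely generated linear groups in characteristic zero. Such a group has $k$-multiple context-free word problem if and only if it is virtually a free product of free abelian groups of rank at most $k$. In particular, the word problem of $F_2\times\Z$ is not multiple context-free, as conjectured by Gilman, Kropholler and Schleimer, and neither is that of a closed hyperbolic surface group.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{language} over a finite alphabet $\Sigma$ is a subset of the free monoid $\Sigma^*$. The \emph{multiple context-free} languages of Seki, Matsumura, Fujii and Kasami \cite{Se91} are generated by grammars that manipulate tuples of words. Bounding the length of the tuples by $k$ gives the \emph{$k$-multiple context-free} languages, and the case $k=1$ gives the context-free ones.

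If $\Sigma=\Sigma^{-1}$ generates a group $G$, then the words representing the identity form the \emph{word problem} $W(G)$. By a theorem of Anisimov \cite{An71}, this language is regular exactly when $G$ is finite. The model for our result is the next case.

\begin{theorem}[Muller, Schupp \cite{MS83}, with Dunwoody \cite{Du85}]
The word problem of a finitely generated group is context-free exactly when the group is virtually free.
\end{theorem}

Salvati \cite{Sa15} proved that $W(\Z^2)$ is $2$-multiple context-free, and Ho \cite{Ho18} proved that $W(\Z^n)$ is $(8\lfloor\frac{n+1}{2}\rfloor-2)$-multiple context-free for every $n$. Gebhardt, Meunier and Salvati \cite{GMS22} lowered this number to $n$, which is optimal by Nederhof \cite{Ne17}. Kropholler and Spriano \cite{KS19} showed that the property passes to free products.

Ho asked which groups have multiple context-free word problem. Gilman, Kropholler and Schleimer \cite{GKS18} excluded nilpotent groups that are not virtually abelian, finite volume hyperbolic $3$-manifold groups, and many right-angled Artin groups; see also Duncan, Elder, Frenkel and Lyu \cite{DEFL25}. It is conjectured in \cite{GKS18} that $F_2\times\Z$ can be excluded too, and the case of surface groups is posed there as a question. As far as we know, both problems have remained open. We show that, among virtually torsion-free groups, the known examples are the only ones.

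\begin{theorem}\label{main}
Let $k\ge1$ and let $G$ be a finitely generated, virtually torsion-free group. The following are equivalent:
\begin{enumerate}
\item $W(G)$ is $k$-multiple context-free.
\item $G$ has a subgroup of finite index isomorphic to $\Z^{n_1}*\cdots*\Z^{n_s}$, where $s\ge0$ and every $n_i\le k$.
\end{enumerate}
\end{theorem}

The implication from (2) to (1) follows from the work just quoted. The converse is new. It assumes neither finite presentation nor any geometric condition on $G$. It does use the hypothesis on torsion, which we have not been able to remove.

\begin{conjecture}
Theorem \ref{main} holds for all finitely generated groups.
\end{conjecture}

As in \cite{MS83}, we use the grammar to cut up loops in the Cayley graph and then apply Stallings' theorem. We also borrow the big powers property from Baumslag \cite{Ba62}, the Zariski topology from \cite{BMR99}, an induction on Green's classes from the theory of factorization forests \cite{Si90}, coned-off graphs and fineness from \cite{Fa98,Bo12}, and an argument on cutsets from Tim\'ar \cite{Ti07}.

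Section \ref{background} fixes the definitions. Section \ref{powers} studies centralizers and products of large powers, and Section \ref{sets} studies the subsets of $G^d$ that a grammar can derive. Section \ref{mainlemma} proves the main lemma, which describes how a derivation can cut a loop. In Section \ref{proof} we build, in any one-ended group that is not virtually abelian, a loop that cannot be cut in this way.

\section{Definitions and background}\label{background}

\begin{definition}
A \emph{$k$-multiple context-free grammar} over $\Sigma$ has finitely many \emph{non-terminals}, each with an \emph{arity} between $1$ and $k$, a \emph{start symbol} of arity $1$, and finitely many \emph{rules}
$$A(w_1,\dots,w_d)\leftarrow B_1(y^1_1,\dots,y^1_{d_1}),\dots,B_p(y^p_1,\dots,y^p_{d_p})\qquad(p\ge0).$$
Here the $w_i$ are words in $\Sigma$ and the variables, and no variable occurs twice in $w_1\cdots w_d$. A \emph{derivation from $A$} is a finite tree of rule applications with root $A$. It derives a tuple of words. The \emph{language} of the grammar consists of the words derived from the start symbol.
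\end{definition}

We use the standard normal form \cite{Se91,Kr03}, which does not increase $k$: every variable occurs in $w_1\cdots w_d$, the variables of each $B_l$ occur in their given order, and there are no useless non-terminals.

Removing the subtree at a node labelled $B$ from a derivation from $A$ leaves a \emph{context}, which maps tuples to tuples. Its \emph{shape} is the monotone map sending $j$ to the index of the component that receives the $j$th variable. Its \emph{rank} is the size of the image of this map. If $B=A$, the context is a \emph{pump at $A$}. We allow the trivial pump.

A node in a derivation of a word $w$ gives a factorization
$$w=c_0t_1c_1\cdots t_dc_d,\qquad d\le k.$$
We call $t=(t_i)$ the \emph{inside} of the node, $c=(c_i)$ its \emph{outside}, and the $2d$ endpoints of the $t_i$ its \emph{cut points}. We write $w=c(t)$. Two facts will be used repeatedly.
\begin{itemize}
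\item \emph{Exchange.} If two nodes, possibly in different derivations, have the same non-terminal, then the inside of one and the outside of the other form a word of the language.
\item \emph{Balance.} There is $\rho\ge1$ such that, if at least $\theta\ge\rho$ letters of $w$ are marked, some node has between $\theta/\rho$ and $\theta$ marked letters inside. (Take the heaviest child of a lowest node with at least $\theta$ marks.)
\end{itemize}

The $k$-multiple context-free languages are closed under rational transductions \cite{Se91}. We need the following known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item Having $k$-multiple context-free word problem does not depend on the generating set. It passes to finitely generated subgroups, to overgroups of finite index, and to free products of two groups \cite{GKS18,KS19}.
\item $W(\Z^n)$ is $k$-multiple context-free if and only if $n\le k$ \cite{GMS22,Ne17}.
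\item A finitely generated virtually nilpotent group with multiple context-free word problem is virtually abelian \cite{GKS18}.
\end{enumerate}
\end{theorem}

A \emph{linear set} is a set $v+\N\pi_1+\dots+\N\pi_l$ of integer vectors, and the $\pi_i$ are its \emph{periods}. The finite unions of linear sets are exactly the sets definable in Presburger arithmetic \cite{GS66}; we call them \emph{definable}. Definable subsets of $\N$ are eventually periodic. The domain of a definable function is a finite union of linear sets, on each of which the function is affine. The next lemma is a standard refinement of Parikh's theorem.

\begin{lemma}\label{periods}
Let $W(G)$ be $k$-multiple context-free and let $a_i,g_i\in G$. The solutions $n\in\N^s$ of $g_0a_1^{n_1}g_1\cdots a_s^{n_s}g_s=1$ form a finite union of linear sets, each of whose periods has at most $2k$ nonzero coordinates.
\end{lemma}

\begin{proof}
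The corresponding words $b_1^{n_1}\cdots b_s^{n_s}$ in new letters form a $k$-multiple context-free language. Refine a grammar for it so that each non-terminal determines which letters occur in each component. The usual proof of Parikh's theorem gives linear sets whose periods count the letters of pumps.

Let $e$ be a pump at $A$ containing $b_i$, and let $t$ be derived from $A$. Then $b_i$ occurs in $e(t)$, and hence in a component of $t$. It is the first or last letter of that component. Otherwise, in a word derived through $e(t)$, that component would contain every $b_i$ and leave none for $e$. So $b_i$ is one of at most $2k$ letters determined by $A$.
\end{proof}

Thus equations between products of powers of fixed elements are definable conditions on the exponents, which may range over $\Z$. A \emph{power word} is a function $f(n)=g_0a_1^ng_1\cdots a_s^ng_s$ on $\N$. Its restriction to an arithmetic progression is again a power word after reparametrization.

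\section{Centralizers and big powers}\label{powers}

In Sections \ref{powers} to \ref{mainlemma}, $G$ is a nontrivial torsion-free group and $W(G)$ is $k$-multiple context-free.

\begin{lemma}\label{growth}
For each $z\neq1$ there is $C$ such that, for all $L\ge1$, the elements of the centralizer $C_G(z)$ of length at most $L$ lie in at most $CL^{2k}$ cosets of $\langle z\rangle$.
\end{lemma}

\begin{proof}
We may assume $z\in\Sigma$. For $p=2,3$, let $K_p$ be the set of sums of at most $12k+1$ terms $\pm p^{-i}$ with $i\ge0$. These sets are compact and $K_2\cap K_3\subset\Z$. So we can fix $D$ such that no point of $[\frac1{2\rho},\frac12]$ is within $2k\cdot2^{-D}$ of both.

Let $T_p$ be the complete $p$-ary tree with $p^D$ leaves, with one extra edge on top. Let $U$ be a set of words of length at most $L$ that represent elements of $C_G(z)$ in distinct cosets of $\langle z\rangle$. Label each edge $e$ of $T_2\sqcup T_3$ by some $u_e\in U$, and let $M$ be large. Put $w_e=u_ew_{e_1}\cdots w_{e_p}u_e^{-1}$ if $e$ has children $e_1,\dots,e_p$. If $e$ ends at a leaf, put
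$$w_e=u_ez^{3^DM}u_e^{-1}\ \text{ in }T_2,\qquad w_e=u_ez^{-2^DM}u_e^{-1}\ \text{ in }T_3.$$
The product $w$ of the words of the two top edges lies in $W(G)$. It is made of \emph{blocks}: labels, inverse labels, and powers of $z$. For each labelling and each $M$, choose a derivation of $w$ and a node whose inside contains a proportion $\alpha\in[\frac1{2\rho},\frac12]$ of the letters of the positive $z$-blocks. Let $\beta$ be the proportion for the negative $z$-blocks.

Assign each cut point to the first block containing it. The \emph{type} of the node records its non-terminal, the block of each cut point and, unless this is a $z$-block, the position in the block. There are at most $CL^{2k}$ types. Call an edge \emph{broken} if a cut point is assigned to one of its blocks. A type \emph{splits} an unbroken edge $e$ if exactly one of the blocks $u_e,u_e^{-1}$ is inside.

Suppose that $|U|$ exceeds the number of types. Fix $M$, a type that splits $e$, and the labels of the other edges. Suppose that two labels $u,u'$ of $e$ both give this type. Exchange produces a trivial word of the same form as $w$, except that $e$ carries $u$ on one side and $u'$ on the other, and the $z$-blocks may have other lengths. Since $z$ commutes with all labels, $u$ and $u'$ lie in the same coset, so $u=u'$. Thus each splitting type occurs for at most a proportion $1/|U|$ of the labellings, and some labelling has a type that splits no edge.

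One labelling and one such type serve for infinitely many $M$. Exchange between two of these values shows that the exponent sum $(\alpha-\beta)6^DM$ of the $z$-blocks inside does not depend on $M$. Hence $\alpha-\beta\to0$.

Colour each edge $e$ by the parity of the number of cut points assigned to blocks before $u_e$. If an edge, its siblings and its parent are unbroken, they have the same colour, because no edge is split. So at most $12k$ edges differ in colour from their parents, and the proportion of odd leaf edges of $T_p$ lies in $K_p$. The $z$-block of an unbroken leaf edge is inside exactly when that edge is odd. Therefore $\alpha$ is within $2k\cdot2^{-D}$ of $K_2$, and $\beta$ is within $2k\cdot3^{-D}$ of $K_3$. Letting $M\to\infty$ contradicts the choice of $D$.
\end{proof}

\begin{lemma}\label{elementary}
There are $N\ge1$ and a conjugation-invariant family of nontrivial subgroups of $G$, called \emph{elementary}, with the following properties.
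\begin{enumerate}
\item Each $a\ne1$ lies in exactly one elementary subgroup $E(a)$. This subgroup contains $C_G(a)$ and is its own normalizer.
\item Each elementary $E$ has a normal abelian subgroup $E^\circ$, of index dividing $N$, which is the centralizer in $G$ of a finite set. The assignment $E\mapsto E^\circ$ commutes with conjugation.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{growth} and Gromov's theorem \cite{Gr81}, finitely generated subgroups of $C_G(z)$ are virtually nilpotent when $z\neq1$. By Theorem \ref{known} they are virtually abelian. It follows that having nontrivial powers that commute is an equivalence relation on $G\setminus\{1\}$.

Fix a class, and let $E$ be its stabilizer under conjugation. Then $E$ contains the class. Choose $B\cong\Z^r$ of maximal rank with $B\setminus\{1\}$ in the class; we have $r\le k$. Every element of the class has a nontrivial power in $B$, so $E$ acts linearly on $B\otimes\Q$.

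Let $x\in E$ act by the matrix $X$. The set of $(n,v,v')\in\N\times B\times B$ with $x^nvx^{-n}=v'$ is a finite union of linear sets. Its fibre over $n$ is a lattice spanning the graph of $X^n$. This fibre is a finite union of translates of monoids, each generated by those periods of one linear set that have first coordinate $0$. One of these finitely many monoids must span the graph of $X^n$. Hence $X$ has finite order, and a power of $x$ commutes with a nontrivial element of $B$. So $E$ consists of the class and $1$, which gives (1).

The image of $E$ is a torsion subgroup of $\mathrm{GL}_r(\Q)$. By the theorems of Schur and Minkowski, it is finite, of order dividing a number $N$ that depends only on $k$. Let $E^\circ$ be the kernel. Each finitely generated subgroup of $E^\circ$ containing $B$ centralizes a finite index subgroup of $B$, and so is virtually abelian of rank $r$ with centre of finite index. Being torsion-free, it is abelian. Thus $E^\circ$ is abelian and equals $C_G(B)$.
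\end{proof}

Note that $x\in E$ if and only if $x^N$ commutes with a fixed nontrivial element of $E^\circ$. So $E$ and the cosets of $E^\circ$ are each defined by finitely many equations. We do not yet know that $E$ is finitely generated.

\begin{lemma}\label{linear}
A power word $f$ with values in an elementary subgroup $E$ has the form $t\mapsto ub^t$ on some arithmetic progression, with $u\in E$ and $b\in E^\circ$.
\end{lemma}

\begin{proof}
After passing to a progression and multiplying by a constant, we may assume that $f$ takes values in $E^\circ$, which we write additively. Fix $0\neq z\in E^\circ$ and let $s=2k+1$. Call $n,n'\in\N^s$ equivalent if $\sum f(n_i)\equiv\sum f(n_i')$ modulo $\langle z\rangle$. This relation is definable. By Lemma \ref{growth}, only $O(L^{s-1})$ classes meet $[0,L]^s$.

The map sending $n$ to the lexicographically first member of its class is definable. So it is affine on some linear set $\Lambda$ with $s$ linearly independent periods, and by the count above it is not injective there. Hence there is $v\neq0$ such that $n$ and $n+v$ are equivalent whenever both lie in $\Lambda$. After scaling $v$ and renumbering, we may assume that $v_1>0$ and that $v$ and $(v_1,0,\dots,0)$ lie in the lattice spanned by the periods.

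Varying only $n_1$, deep inside $\Lambda$, shows that $f(n_1+v_1)-f(n_1)$ is constant modulo $\langle z\rangle$ along arbitrarily long progressions of difference $v_1$. By definability, it is constant along an infinite one. There $f$ takes values in a finitely generated subgroup of $E^\circ$. Its coordinates in a basis of that subgroup are definable functions, so they are affine on a further progression.
\end{proof}

\begin{proposition}[Big powers]\label{BP}
Let $m\ge1$, let $a_1,\dots,a_m\neq1$ satisfy $E(a_i)\ne E(a_{i+1})$ for $i<m$, and let $g\in G$. Then $a_1^{n_1}\cdots a_m^{n_m}\neq g$ whenever all $|n_i|$ are large enough.
\end{proposition}

\begin{proof}
Take a counterexample with $m$ minimal. After inverting some $a_i$, Lemma \ref{periods} gives solutions $(n_i+t\pi_i)$, $t\in\N$, with all $\pi_i>0$. Let $b_i$ be the conjugate of $a_i^{N\pi_i}$ by $a_1^{n_1}\cdots a_{i-1}^{n_{i-1}}$, and put $E_i=E(b_i)$. Then $b_i\in E_i^\circ$, $E_i\ne E_{i+1}$, and
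\begin{equation}\label{polygon}
b_1^n\cdots b_m^n=1\qquad\text{for all }n\in\N.
\end{equation}
Clearly $m\ge3$. Minimality and Lemma \ref{linear} give the following.
\begin{itemize}
\item[($\dagger$)] Let $1\le j<m$, and let $f_1,\dots,f_j$ be injective power words with values in elementary subgroups $F_1,\dots,F_j$. If $F_i\ne g_iF_{i+1}g_i^{-1}$ for all $i<j$, then $f_1g_1f_2\cdots g_{j-1}f_j$ is not constant.
\end{itemize}

We claim that for all large $n$ the sides of the polygon \eqref{polygon} determine distinct elementary subgroups. That is, for $i<j$, the element $h(n)=b_{i+1}^n\cdots b_{j-1}^n$ does not conjugate $E_j$ to $E_i$. This is clear if $j=i+1$. Otherwise, if it fails infinitely often, it fails on a progression starting at some $n_0$. There $f(n)=h(n_0)h(n)^{-1}$ lies in $E_i$, and on a further progression $f$ is constant or injective. In both cases the constant product $f(n)b_{i+1}^n\cdots b_{j-1}^n$ contradicts $(\dagger)$.

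By \eqref{polygon}, each $b_i^{\pm n}$ equals a product $w$ of the other $m-1$ factors, with suitable signs. So it also equals $b_i^rwb_i^{-r}$ for any $r$. Starting from \eqref{polygon}, make this substitution in every factor, with a separate parameter $r$ each time. Repeat until there are more than $2k$ factors of the form $b_i^{\pm n}$. These factors are the leaves of a tree. Each node $\nu$ other than the root stands for some $b_i^{\pm n}$, and has a parameter $r_\nu$ unless it is a leaf.

Now regard all exponents in the resulting word as independent unknowns, and apply Lemma \ref{periods}. Let $v(n,\mathbf r)$ be the solution just constructed. Fix a nonprincipal ultrafilter on $\N$. For each $\mathbf r$, choose one of the finitely many linear sets that contains $v(n,\mathbf r)$ for almost all $n$. By the product Ramsey theorem, the same set $\Lambda$ is chosen throughout some box $\prod_\nu\{r_\nu,r'_\nu\}$ with $r_\nu\ne r'_\nu$. Fix a large $n$ with $v(n,\mathbf r)\in\Lambda$ for all $\mathbf r$ in the box. Since $\Lambda$ contains infinitely many vectors with the same $\mathbf r$, it has a nonzero period $\pi$ supported on the leaves. Then $v(n,\mathbf r)+t\pi$ is a solution for all $t\in\N$ and all $\mathbf r$ in the box.

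Let $f_\nu(t)$ be the value of the subword belonging to a non-root node $\nu$ in this solution. Changing $r_\nu$ alone leaves the total equal to $1$, so it leaves $f_\nu(t)$ unchanged. Hence, if $\nu$ is not a leaf, the product of the values of its children commutes with a nontrivial power of the corresponding $b_i$. This product then lies in $E_i$, and it commutes with $b_i$ because $E_i^\circ$ is normal, abelian and torsion-free. Thus $f_\nu$ takes values in $E_i$ and is the product of the values of the children. Fix $\mathbf r$, and pass to a progression of $t$ on which every $f_\nu$ is constant or injective.

Call $\nu$ \emph{frozen} if $\pi$ vanishes on all leaves below it, so that $f_\nu=b_i^{\pm n}$. We show by induction from the leaves that if a non-root node $\nu$ is not frozen, then $f_\nu$ is injective and $\nu$ has no frozen child. This is clear for leaves. Otherwise, consider the relation expressing $f_\nu$ through its children. It is the polygon \eqref{polygon}, read from some side in one of the two directions, with some sides replaced by power words in the same subgroups. Two consecutive unfrozen terms are separated only by original sides, so they satisfy the hypothesis of $(\dagger)$. If $f_\nu$ were constant, or some child frozen, there would be between $1$ and $m-1$ injective terms, contrary to $(\dagger)$.

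For the same reason the root has no frozen child. So no leaf is frozen. But $\pi$ has at most $2k$ nonzero coordinates, a contradiction.
\end{proof}

\section{Word maps and derivable sets}\label{sets}

A \emph{word map} $G^q\to G^d$ is a map whose coordinates are products of constants, variables and inverses of variables. An \emph{equation} is a condition $W=1$ with $W$ a word map to $G$. We give $G^q$ the Zariski topology, whose closed sets are generated by the solution sets of equations. Word maps are continuous, and $\overline X\times\overline Y\subset\overline{X\times Y}$. A nonempty set is \emph{irreducible} if any finitely many equations, each failing somewhere on it, fail at a common point of it. Products of irreducible sets are irreducible, as one sees by choosing one factor at a time.

\begin{lemma}\label{cyclic}
The closure of a nonempty subsemigroup of $G^q$ contains the subgroup it generates. For any subgroup $P\le G^q$, the subgroup $P^N$ generated by the $N$th powers is irreducible.
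\end{lemma}

\begin{proof}
Let $W$ be a word map to $G$ and let $p\in G^q$. Then $W(p^{Nn})$ has the form $a_1^n\cdots a_m^nW(1)$, with each $a_i$ in some $E^\circ$. Merge neighbours that lie in the same $E^\circ$, and delete trivial factors. Proposition \ref{BP} then shows that $n\mapsto W(p^{Nn})$ is constant or finite-to-one on $\Z$.

So an equation satisfied by $hp^nh'$ for infinitely many $n$ in a residue class modulo $N$ holds on the whole class. Consequently a closed set containing $hp^nh'$ for all $n\ge1$ contains it for all $n\in\Z$. Applying this to $p_1^{n_1}\cdots p_l^{n_l}$, one exponent at a time, proves the first statement. Also $\langle p^N\rangle$ is irreducible. Any finite subset of $P^N$ lies in a set $\langle p_1^N\rangle\cdots\langle p_l^N\rangle$, which is irreducible, and this proves the second statement.
\end{proof}

Call a subgroup $P\le G^q$ \emph{tidy} if each of its coordinate projections lies either in some $E^\circ$ or in no elementary subgroup. Products of tidy groups are tidy. For arbitrary $P\le G^q$, let $P^\circ$ consist of those $p\in P$ with $p_i\in E^\circ$ whenever the $i$th projection of $P$ lies in $E$. By Lemma \ref{elementary}, $P^\circ$ is a tidy normal subgroup of index at most $N^q$, and $P\mapsto P^\circ$ commutes with conjugation.

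A \emph{syllable} on a tidy group $P$ is a map $p\mapsto\psi(p)^e$, where $e\ne0$ and $\psi$ is a word map that restricts to a nontrivial homomorphism $P\to G$, of one of two kinds. Either $\psi(P)\subset E^\circ$ and $e=1$, and we call the syllable \emph{abelian in $E$}; or $\psi(P)$ lies in no elementary subgroup. A product of syllables is \emph{reduced} if no two neighbours are abelian in the same $E$ or have the same homomorphism $\psi$. By moving constants to the right and merging neighbours, any word map $W\colon P\to G$ can be written as a reduced product times $W(1)$.

\begin{lemma}\label{reduced}
Let $P$ be tidy.
\begin{enumerate}
\item A nonempty reduced product is not constant on $P$.
\item If $W$ is a word map with $W(P)$ in an elementary subgroup $E$, then $p\mapsto W(p)W(1)^{-1}$ is a homomorphism into $E^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) with $P^N$ in place of $P$. Suppose that $\prod\psi_l^{e_l}=1$ on $P^N$, and apply Proposition \ref{BP} to the powers of any $p\in P^N$. It shows that one of the equations $\psi_l(p)=1$ or $[\psi_l(p)^N,\psi_{l+1}(p)^N]=1$ holds. By irreducibility, one of them holds on all of $P^N$. It is of the second kind, as $G$ is torsion-free. Write $\varphi=\psi_l$ and $\psi=\psi_{l+1}$.

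Choose $p\in P^N$ with $\varphi(p),\psi(p)\neq1$. These two elements lie in the same $E$. For $q\in P$, the equation at $qpq^{-1}$ gives $\varphi(q)E\varphi(q)^{-1}=\psi(q)E\psi(q)^{-1}$, so $\psi(q)^{-1}\varphi(q)\in E$. If $\varphi(P)\subset E$, then both syllables are abelian in $E$. If not, replacing $p$ by a suitable conjugate shows that $\psi(q)^{-1}\varphi(q)$ also lies in a different elementary subgroup, so $\varphi=\psi$ on $P$. Either way the product is not reduced.

It follows that an equation valid on $P^N$ is valid on $P$, so $P$ is irreducible. In (2), the set $W(P)$ therefore lies in a single coset of $E^\circ$. So $W\cdot W(1)^{-1}$ commutes with any fixed $1\ne z\in E^\circ$. Write it as a reduced product, remove the last syllable if that is abelian in $E$, and call the rest $W_1$. By Lemma \ref{elementary}(1), the product $W_1\cdot(zW_1^{-1}z^{-1})$ is reduced. It is identically $1$, so $W_1$ is empty.
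\end{proof}

A \emph{sheet} is the image of a tidy group under a word map. A nonempty set $X\subset G^d$ is \emph{good} if each of its finite subsets lies in a sheet contained in $X$. Points are good, and so are products of good sets and their images under word maps.

A subset of $G^d$ is \emph{derivable} if it consists of the values of the tuples derived from one non-terminal of some multiple context-free grammar over $\Sigma$, with arities of any size. The outsides of the nodes with a given non-terminal also form a derivable set, since the outside of a node is assembled from the outside of its parent and the insides of its siblings.

\begin{proposition}\label{cover}
For every derivable set $T$ there are finitely many good sets whose union contains $T$ and is contained in $\overline T$.
\end{proposition}

\begin{proof}
Fix the grammar, and regard contexts as word maps.

\smallskip\noindent\emph{Step 1: groups attached to pumps.} Let $A$ have arity $d$. The shapes of the pumps at $A$ form a finite monoid $S_A$. Write a pump $a$ of rank $r$ as $\iota_a\pi_a$. Here $\pi_a\colon G^d\to G^r$ lists the components that contain variables, and $\iota_a$ inserts the remaining components, which are constant.

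Suppose that $a$, $b$ and $ayb$ have rank $r$, where $a,b,y$ are pumps at $A$. Then $\pi_ay\iota_b$ is formally a map $(x_i)\mapsto(g_ix_ih_i^{-1})$, and we identify it with $(g_i,h_i)_i\in G^{2r}$. Let $M(a,b)\subset G^{2r}$ be the set of elements obtained as $y$ varies. Then $M(a,b)M(b,c)\subset M(a,c)$. Let $P(a)$ be the group generated by $M(a,a)$. Call $a,b$ \emph{linked} if $M(a,b)$ and $M(b,a)$ are nonempty. In that case, multiplying by an element of $M(b,a)$ shows that
\begin{equation}\label{linked}
P(a)=\mu P(b)\mu^{-1}\quad\text{and}\quad\mu'\mu^{-1}\in P(a)\qquad\text{for all }\mu,\mu'\in M(a,b).
\end{equation}

Call $x\in S_A$ \emph{regular} if $xyx=x$ for some $y\in S_A$. For such $x$, of rank $r$, fix pumps $a_x$ and $y_x$ with shapes $x$ and $y$. Write points of $G^d$ as $(t',\tau)$, where $t'\in G^r$ lists the coordinates in the image of $x$, and let $\iota_\tau(t')=(t',\tau)$. The element $m(\tau)=\pi_{a_x}y_x\iota_\tau\in G^{2r}$ is a word map in $\tau$. The formula
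$$\theta^x_g(t',\tau)=\bigl(m(\tau)^{-1}g\,m(\tau)\cdot t',\ \tau\bigr)$$
defines an action of $G^{2r}$ on $G^d$, given by a word map in $(g,t',\tau)$. Any pump $e$ of shape $x$ is linked to $a_x$. So by \eqref{linked}, for all $s\in G^r$,
\begin{equation}\label{orbit}
\theta^x_{P(a_x)}(\iota_es)=\iota_e(P(e)s)\qquad\text{and}\qquad\theta^x_{P(a_x)^\circ}(\iota_es)=\iota_e(P(e)^\circ s).
\end{equation}

\smallskip\noindent\emph{Step 2: profiles.} The \emph{profile} of a derivation is the set of pairs $(B,x)$ such that some context from its root to a node labelled $B$ has shape $x$. There are finitely many profiles. The profile is determined, monotonically, by the rule at the root and the profiles of the children. Let $Y(A,\p)$ be the closure of the set of values of derivations from $A$ whose profile contains $\p$. Each rule maps a product of such sets into the set for the resulting profile.

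Suppose that $(A,x)\in\p$ with $x$ regular. We claim that $\theta^x_{P(a_x)}$ preserves $Y(A,\p)$. A derivation whose profile contains $\p$ has the form $e(D)$, with $e$ of shape $x$. If $eye$ has the same rank as $e$, then it has the same shape, by monotonicity. So the profile of $eye(D)$ contains $\p$ too. Hence $\iota_e\mu\pi_e(D)\in Y(A,\p)$ for all $\mu\in M(e,e)$, and by Lemma \ref{cyclic} for all $\mu\in P(e)$. The claim follows from \eqref{orbit} and continuity.

Let $\Theta(A,\p)$ be the group of maps generated by the $\theta^x_{P(a_x)^\circ}$, for all such $x$. If $X\subset Y(A,\p)$ is good, then $\Theta(A,\p)X$ is a good subset of $Y(A,\p)$.

\smallskip\noindent\emph{Step 3: the induction.} Call a set $\D$ of derivations \emph{tame} if, for all $A$ and $\p$, the values of its members with root $A$ and profile $\p$ lie in finitely many good subsets of $Y(A,\p)$.

Let $\Xi$ be a set of pairs $(A,x)$ with $x\in S_A$. Let $\D[\Xi]$ consist of the derivations that have a \emph{top}, by which we mean a set of nodes, possibly empty and closed under taking ancestors, such that:
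\begin{itemize}
\item the subderivations hanging from the top belong to $\D$;
\item every nontrivial pump between two nodes of the top has its non-terminal and shape in $\Xi$.
\end{itemize}
We show by induction on $|\Xi|$ that $\D[\Xi]$ is tame whenever $\D$ is. Taking $\D=\emptyset$ and $\Xi$ maximal then proves the proposition. If $\Xi=\emptyset$, tops have bounded size, and we need only apply finitely many rules.

Otherwise, fix $A$ occurring in $\Xi$. Let $J$ be minimal among the $\mathcal J$-classes of $S_A$ that meet $\{x:(A,x)\in\Xi\}$. (Recall that $x\le_{\mathcal J}x'$ means $x\in S_Ax'S_A$.) All elements of $J$ have the same rank $r$. Put $\Xi'=\Xi\setminus(\{A\}\times J)$. A \emph{$J$-pump} is a nontrivial pump at $A$ with shape in $J$.

Let $\D_n$ consist of the members of $\D[\Xi]$ with a top in which no downward path contains more than $n$ edge-disjoint $J$-pumps. Then $\D_0\subset\D[\Xi']$. Cutting at the first lower end of a $J$-pump on each path shows that $\D_{n+1}\subset\D_n[\Xi']$. So every $\D_n$ is tame. We will prove the following for a suitable $n$.
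\begin{itemize}
\item[($\ddagger$)] If $D\in\D[\Xi]\setminus\D_n$ has root $A$ and profile $\p$, then some smaller $D'\in\D[\Xi]$ has the same root and profile, and has its value in the same $\Theta(A,\p)$-orbit.
\end{itemize}
By iteration and Step 2, the set $\D^A$ of members of $\D[\Xi]$ with root $A$ is then tame. Cutting at the first nodes labelled $A$ gives $\D[\Xi]\subset(\D\cup\D^A)[\Xi']$, which completes the induction.

To prove $(\ddagger)$, take the lower ends of $n+1$ disjoint $J$-pumps on a path in the top of $D$. By the minimality of $J$, the pumps between these nodes, and from the root to them, are all $J$-pumps. Put $l=2N^{2r}+1$. If $n$ is large, we can choose $l+1$ of these nodes so that:
\begin{itemize}
\item the pumps from the root to them have the same shape $x$;
\item their subderivations have the same profile, and also the same profile when only nodes of the top are counted.
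\end{itemize}
These nodes give a factorization $D=cw_1\cdots w_l(D_0)$. By the second condition, deleting any of the $w_i$ preserves the profile of $D$ and creates no new pump shape in the top.

By the first condition, every product $cw_{i_1}\cdots w_{i_j}$ has shape $x$, so each $w_iw_j$ has rank $r$. The class $J$ contains the product of two of its elements, so all its elements are regular \cite{Howie}. In particular $x$ is regular, and it follows that $c$ is linked to every $w_i$. The value of $D$ is $\iota_c\mu\pi_{w_l}(D_0)$, where
$$\mu=(\pi_c\iota_{w_1})(\pi_{w_1}\iota_{w_2})\cdots(\pi_{w_{l-1}}\iota_{w_l})\in M(c,w_l).$$
Deleting $w_{2j}$ affects only the two factors that involve it. By \eqref{linked}, it replaces $\mu$ by $g_j\mu$ with $g_j\in P(c)$. Deleting all of $w_{2i},w_{2i+2},\dots,w_{2j}$ therefore replaces $\mu$ by $g_i\cdots g_j\mu$. As $P(c)^\circ$ has index at most $N^{2r}$, one such product with $1\le i\le j\le N^{2r}$ lies in $P(c)^\circ$. By \eqref{orbit}, this deletion gives $D'$.
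\end{proof}

\begin{lemma}\label{fg}
Every elementary subgroup $E$ is finitely generated.
\end{lemma}

\begin{proof}
We first find a derivable set $Y$ with $E^\circ\subset Y\subset E$. Fix $1\neq z\in E^\circ$. Consider the words $yb^iy'\bar b^j$ such that $yz^iy'z^{-j}=1$, where $b,\bar b$ are new letters and $y,y'$ are written in disjoint copies of $\Sigma$. Take a grammar for this language in which each non-terminal determines the components that contain letters of $y$, and those that contain letters of $y'$. Call a pump \emph{pure} if it contains a letter and all its letters are $b$ or $\bar b$. Let $Y$ be the set of values of $y$ in derivations that contain a pure pump. This is a finite-state condition on derivations, so $Y$ is derivable.

If $y\in E^\circ$ and $i$ is large, every derivation of $yb^iy^{-1}\bar b^i$ contains a pure pump. So $E^\circ\subset Y$. Conversely, deleting a pure pump changes $(i,j)$. It does not change $y$ or $y'$, because the pump maps the components containing their letters bijectively, in order, to one another. So each $y\in Y$ conjugates one nontrivial power of $z$ to another, and lies in $E$.

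Now fix a grammar for $Y$. For each non-terminal, use Proposition \ref{cover} to cover the insides by good sets $X$ and the outsides by good sets $X'$. As $E$ is closed, $c(t)\in E$ for all $t\in X$ and $c\in X'$. Lemma \ref{reduced}(2), applied to a product of two sheets, shows that for $t,t'\in X$ the element $c(t)c(t')^{-1}$ does not depend on $c\in X'$.

For each $X$ that contains the value of a derivation, fix one such derivation. Let $s$ bound their sizes. Any derivation of size greater than $s$ has a subderivation whose size is greater than $s$ but bounded. Replace this by the fixed derivation for a set $X$ containing its value. The size drops, and the value is multiplied by one of finitely many elements of $E$. Hence $Y$ lies in a finitely generated subgroup of $E$. That subgroup contains $E^\circ$, which has finite index.
\end{proof}

\section{Notation and main lemma}\label{mainlemma}

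Let $\Gamma$ be the Cayley graph of $G$, with metric $d$, and write $\Nb_K(X)$ for the $K$-neighbourhood of $X$ in $\Gamma$. Fix a grammar for $W(G)$, and read its words as closed paths in $\Gamma$, starting at any vertex. The cut points of a node are then vertices $x_1,\dots,x_{2d}$, and we put
$$\xi=\sum_i(-1)^ix_i\in\Z[G].$$

\begin{lemma}[Main lemma]\label{cuts}
There are $\kappa\in\N$ and a finite family $\mathcal P$ of elementary subgroups such that, for every node of every derivation, $\xi$ is a sum of at most $\kappa$ \emph{basic chains}. These are the chains
$$\pm(x-xs)\qquad\text{and}\qquad\pm(x-xa+xab-xb),$$
where $x\in G$, $s\in\Sigma$, and $a,b\in E^\circ$ for some $E\in\mathcal P$.
\end{lemma}

\begin{proof}
Replace $c_d$ by $c_dc_0$. By Proposition \ref{cover}, it suffices to fix good sets $X,Y\subset G^d$ with
$$t_1c_1\cdots t_dc_d=1\qquad\text{for all }t\in X,\ c\in Y,$$
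and to prove the statement for the alternating sums of the vertices of these polygons. The situation is invariant under rotating the polygon, and rotation by one side interchanges $X$ and $Y$. We use induction on $d$. If $d=1$, then $t_1$ is constant and we are done.

Let $d\ge2$. Suppose that some coordinate is constant, say $c_1=g$ on $Y$. The two ends of this side contribute $|g|$ basic chains. Merging $t_1gt_2$ into one side gives a pair of good sets in $G^{d-1}$, and induction applies.

Suppose now that no coordinate is constant. Choose sheets in $X$ and $Y$, parametrized by tidy groups $P$ and $P'$, on which no coordinate is constant. By including finitely many more points we can also arrange the following: if the quotients $uv^{-1}$ of the values of a coordinate on $X$ or $Y$ do not all lie in one $E^\circ$, then the same is true on the sheet.

Write each coordinate in reduced form, substitute into the polygon, and move the constants to the right. We get a nonempty product of syllables on $P\times P'$ that is identically $1$. Group the abelian syllables into maximal runs of neighbours that are abelian in the same subgroup. By Lemma \ref{reduced}(1), some run has trivial product.

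Neighbours in a run come from different coordinates, so they depend alternately on $P$ and on $P'$. The syllables depending on $P$ must cancel among themselves, as must the others. So the run has at least four terms, and its second and third terms are entire coordinates. After a rotation, these are $c_1$ and $t_2$. By the choice of sheets, there are $g,h\in G$ and an elementary subgroup $E$ such that
$$\alpha=c_1g^{-1}\in E^\circ\ \text{ on }Y,\qquad\beta=gt_2h^{-1}g^{-1}\in E^\circ\ \text{ on }X.$$
Since $\alpha$ and $\beta$ commute,
$$t_1c_1t_2c_2=(t_1\beta)(\alpha ghc_2).$$
The first bracket is a word map in $t$ and the second is a word map in $c$. So we again obtain a pair of good sets in $G^{d-1}$. If $x$ is the end of $t_1$, then $x-x\alpha g+x\alpha\beta gh$ has been replaced by $x\beta$. The difference is $x-x\alpha+x\alpha\beta-x\beta$ plus a bounded number of basic chains of the first kind. Induction finishes the proof.
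\end{proof}

At the cost of increasing $\kappa$, we may assume that $\mathcal P$ is nonempty and that its members are pairwise non-conjugate. A \emph{flat} is a left coset of a member of $\mathcal P$. Distinct flats have distinct stabilizers. Let $\hG$ be obtained from $\Gamma$ by adding, for each flat $Q$, a \emph{$Q$-edge} between any two points of $Q$. We call these \emph{flat edges}, and write $\hd$ for the metric of $\hG$.

For each $E\in\mathcal P$, fix words in $\Sigma$ for a finite symmetric generating set of $E$. Concatenating them gives paths in $\Gamma$ \emph{along} a flat $Q$. These stay in $\Nb_\omega(Q)$ for a constant $\omega$.

For each $E\in\mathcal P$, also choose an injective homomorphism $\lambda\colon E^\circ\to\R$. Extend it to $E$ by $\lambda(ay)=\lambda(a)$, for $a\in E^\circ$ and $y$ in a fixed transversal. Choose a representative $g$ of each flat $Q=gE$, and put $\lambda_Q(gy)=\lambda(y)$. The \emph{displacement} of a $Q$-edge from $x$ to $x'$ is $\lambda_Q(x')-\lambda_Q(x)$. It is bounded in terms of $d(x,x')$. Moreover, $\lambda_Q$ vanishes on every chain $x-xa+xab-xb$ with $x\in Q$ and $a,b\in E^\circ$.

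\begin{lemma}\label{fine}
For every $\ell$ there is $C$ such that the following hold for all flats $Q$.
\begin{enumerate}
\item If a path of length at most $\ell$ in $\hG$ joins $x,x'\in Q$ and has no $Q$-edge, then $d(x,x')\le C$.
\item In a closed path of length at most $\ell$ in $\hG$, the displacements of the $Q$-edges have sum at most $C$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails for a sequence of paths. By taking shortcuts, assume that each uses any flat at most once, and close it up with a $Q$-edge. Pass to a subsequence in which the label of each edge is either constant, or tends to infinity in a fixed coset of some $E^\circ$. We obtain solutions of a fixed equation $g_0a_1g_1\cdots a_sg_s=1$, where $s\ge1$ and each $a_i$ tends to infinity in $E_i^\circ$. As the flats are distinct, $E_i\ne g_iE_{i+1}g_i^{-1}$.

By Lemmas \ref{fg} and \ref{periods}, the solutions form a finite union of linear sets. On one of these no $a_i$ is constant, so it contains a ray along which every $a_i$ moves. This contradicts Proposition \ref{BP}.

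For (2), apply (1) to the subpaths between consecutive $Q$-edges.
\end{proof}

\begin{lemma}\label{cycles}
There is $\ell$ such that every closed path in $\Gamma$ is, modulo $2$, a sum of closed paths of length at most $\ell$.
\end{lemma}

\begin{proof}
Take a derivation of the path. By Lemma \ref{cuts}, the edges inside a node $\nu$ can be completed to a mod $2$ cycle $z_\nu$ by adding at most $2\kappa$ edges of $\hG$. At the root we add none. The path is the sum, over all $\nu$, of the cycles $z_\nu+\sum z_\mu$, where $\mu$ runs over the children of $\nu$. Each of these has bounded length in $\hG$.

By splitting along flat edges, each is a sum of cycles of two kinds: cycles made of $Q$-edges for a single $Q$, and cycles of bounded length that use each flat at most once. Replace each flat edge by a fixed path along its flat, as short as possible. Cycles of the first kind become sums of short cycles, because the members of $\mathcal P$ are finitely presented. Cycles of the second kind become short, by Lemma \ref{fine}(1).
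\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{restated}
Let $G$ be finitely generated and virtually torsion-free. Then $W(G)$ is $k$-multiple context-free if and only if $G$ is virtually a free product of free abelian groups of rank at most $k$.
\end{restated}

\begin{proof}
The ``if'' direction is contained in Theorem \ref{known}. For the converse, we may assume that $G$ is torsion-free. By the theorems of Grushko and Stallings \cite{St68}, $G$ is a free product of a free group and finitely many one-ended groups $G_i$. Each $G_i$ has $k$-multiple context-free word problem.

It suffices to show that each $G_i$ is virtually abelian. Indeed, choose a normal free abelian subgroup $A_i$ of finite index in each $G_i$. It has rank at most $k$ by Theorem \ref{known}. By Kurosh's theorem, the kernel of $G\to\prod G_i/A_i$ then has the required form.

So assume, for a contradiction, that $G$ is torsion-free, one-ended and not virtually abelian. We use the notation of Section \ref{mainlemma}.

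\begin{claim}\label{unbounded}
The graph $\hG$ is unbounded.
\end{claim}

\begin{proof}
Take $E\in\mathcal P$, $1\neq a\in E$ and $g\notin E$. Consider the path spelling $(a^ng)^j$, with each $a^n$ a flat edge, and let $n$ be large in terms of $j$. Consecutive flat edges lie in different flats. In fact all $j$ flats are different. Otherwise, a closest pair of edges in the same flat would give a closed path in which another of the long edges is the only edge in its flat, contrary to Lemma \ref{fine}(1). By the same lemma, a geodesic between the endpoints has an edge in each of the $j$ flats.
\end{proof}

Let $V_j(M)$ be the set of endpoints of paths in $\hG$ that start at $1$, have at most $M$ edges of $\Gamma$, and have at most $j$ flat edges, each with displacement in $[-M,M]$. Put $V_{-1}(M)=\emptyset$. These sets may be infinite, but we will show that they cannot separate $\Gamma$ on a large scale. We begin with a single flat.

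\begin{claim}\label{local}
Let $M,M_0\ge1$. For a flat $Q$ and $o\in Q$, put
$$S=\{y\in Q:|\lambda_Q(y)-\lambda_Q(o)|\le M_0\}.$$
There are $K>K_1\ge M$ such that for every $L$ there is $L'\ge L$ with the following property. Any two vertices at distance $K_1+1$ from $S$, and at distance more than $L'$ from $o$, are joined by a path in $\Nb_K(Q)$ that avoids $\Nb_M(S)$ and $\Nb_L(o)$. The constants do not depend on $Q$ or $o$.
\end{claim}

\begin{proof}
By translating, we may assume that $Q=E\in\mathcal P$ and that $o$ lies in a fixed finite set. We identify $Q$ coarsely with the lattice $E^\circ\cong\Z^r$. If $r=1$, then $S$ is finite and the claim is vacuous for large $L'$. Let $r\ge2$.

The group $E^\circ$ has finitely many orbits on the edges leaving $\Nb_M(Q)$. So it has finitely many orbits of components $Y$ of the complement, and the stabilizer of $Y$ has finitely many orbits on the boundary of $Y$. If the stabilizer is trivial, then $Y$ has finite boundary, and so is finite because $G$ is one-ended. The finite components lie in a bounded neighbourhood of $Q$, so by Claim \ref{unbounded} there is an infinite one. Through each boundary vertex $y$ of an infinite component $Y$, we can therefore choose a bi-infinite path in $Y$ that stays uniformly close to an orbit $\langle a\rangle y$, with $1\ne a\in E^\circ$ taken from a finite set. Call these paths and their translates \emph{tracks}. Since $\lambda(a)\neq0$, a track passes from one side of $S$ to the other.

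Call $y\in Q$ \emph{high} if $\lambda_Q(y)-\lambda_Q(o)>H$, and \emph{low} if this difference is less than $-H$. Choose $H$ so that such points are much farther from $S$ than $M$, $\omega$ and all the bounds in the last paragraph. The remaining points of $Q$ lie within a bounded distance of $S$. Choose $K_1$ much larger than this distance and the earlier bounds, and then choose $K$ larger still.

Let $x$ be at distance $K_1+1$ from $S$, and far from $o$. Follow a geodesic from $x$ towards $Q$. If $x$ lies in $\Nb_M(Q)$ or in a finite component, we soon reach a high or low point without meeting $\Nb_M(S)$. Otherwise we reach the boundary of the infinite component containing $x$. From there, follow a track in a direction in which the Euclidean distance from $o$ does not decrease, up to a bounded error. Continue until the track is near a high or low point, and step across to that point.

In both cases we have stayed far from $o$. As $r\ge2$, high points far from $o$ are joined to one another by paths along $Q$ that avoid $\Nb_M(S)$ and $\Nb_L(o)$. The same holds for low points. Finally, a track translated far from $o$ joins high points to low points.
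\end{proof}

\begin{claim}\label{nosep}
For all $j\ge0$ and $M\ge1$ there is $M'$ such that any two vertices outside $V_j(M')$ are joined by a path in $\Gamma$ that avoids $V_j(M)$.
\end{claim}

\begin{proof}
For $j=0$ this holds because $G$ is one-ended. Assume it for $j$, and fix $M$. Call a flat \emph{new} if it meets $V_j(M)$ but not $V_{j-1}(M)$. If $Q$ is new, then no path witnessing membership in $V_j(M)$ has a $Q$-edge. So $Q\cap V_j(M)$ has bounded diameter, by Lemma \ref{fine}(1). Choose $o_Q$ in this set. Define $S_Q$ as in Claim \ref{local}, with $M_0$ so large that $S_Q$ contains the end of every $Q$-edge that starts in $V_j(M)$ and has displacement in $[-M,M]$. Take $K_1$ and $K$ from that claim.

For all large $M_1$ we have
\begin{equation}\label{layers}
V_{j+1}(M)\subset V_j(M_1)\cup\bigcup_{Q\text{ new}}\Nb_M(S_Q).
\end{equation}
To see this, consider a witnessing path with $j+1$ flat edges, the last of them in $Q$. If $Q$ is new, the endpoint lies in $\Nb_M(S_Q)$. If not, we can reach $Q$ using at most $j-1$ flat edges. We then go to the end of the last flat edge by a single $Q$-edge, whose displacement is bounded by Lemma \ref{fine}(2).

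By Lemma \ref{fine}(1), there is $L$ with the following property. If $Q$ is new and $x\in\Nb_K(Q)\setminus\Nb_L(o_Q)$, then
\begin{itemize}
\item[(i)] $x\notin\Nb_K(Q')$ for every other new flat $Q'$;
\item[(ii)] if $x\in V_{j+1}(M)$, then $x\in\Nb_M(S_Q)$.
\end{itemize}
For (i), note that otherwise we could travel from $o_Q$ through $1$, $o_{Q'}$ and $x$ back to $Q$, in boundedly many steps and without a $Q$-edge. For (ii), a witnessing path must have a $Q$-edge for the same reason. Since $Q$ is new, this is its $(j+1)$st flat edge.

Take $L'$ from Claim \ref{local}, and take $M_1\ge M+L'$ satisfying \eqref{layers}. Let $M'\ge M+M_0+K_1$ be given by the induction hypothesis for $M_1$. Two vertices outside $V_{j+1}(M')$ lie in no $\Nb_{K_1}(S_Q)$. They are joined by a path that avoids $V_j(M_1)$, and hence every $\Nb_{L'}(o_Q)$. Consider the maximal subpaths lying in the sets $\Nb_{K_1}(S_Q)$, each extended by one edge at both ends. By (i), those belonging to different flats are disjoint. Replace each by the path from Claim \ref{local}. By (ii) and \eqref{layers}, the result avoids $V_{j+1}(M)$.
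\end{proof}

We now construct a loop that violates the main lemma. Let $\ell$ be as in Lemma \ref{cycles}. Choose $h$ large in terms of $k,\rho,\kappa,\omega$, and put $m=h+\omega+\kappa+\ell+1$. By Claim \ref{unbounded}, there is a geodesic in $\hG$ of length $2(m+\omega+2)$ with midpoint $1$. Replace its flat edges by paths along flats. This gives a path $u$ in $\Gamma$, say from $p$ to $q$. Let $u_0$ be the part of $u$ that comes from the middle $2h$ edges.

Let $B$ be the ball of radius $m$ about $1$ in $\hG$. For each $x\in B$, choose a geodesic $\gamma_x$ in $\hG$ from $1$ to $x$. Let $\Phi(x)$ be the sum of the displacements of its flat edges. We will introduce one more large parameter $R$, and $O(1)$ will denote a bound independent of $R$. By Lemma \ref{fine}(2), for $x,x'\in B$,
\begin{equation}\label{Phi}
\Phi(x')-\Phi(x)=
\begin{cases}
O(1)&\text{if }d(x,x')=O(1),\\
\lambda_Q(x')-\lambda_Q(x)+O(1)&\text{if }x,x'\text{ lie in a flat }Q.
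\end{cases}
\end{equation}
So $\Phi$ is $O(1)$ on every basic chain supported in $B$. It is also $O(1)$ on the finite path $u_0\subset B$. Let $\Omega$ be the component of $1$ in the subgraph of $\Gamma$ spanned by $\{x\in B:|\Phi(x)|\le R\}$. For large $R$, it contains $u_0$.

\begin{claim}\label{contained}
$\Omega\subset V_m(M)$ for some $M$.
\end{claim}

\begin{proof}
We show that for $x\in\Omega$, every vertex $y$ of $\gamma_x$ is within $O(1)$ of $\Omega$ in $\Gamma$. We use downward induction on $\hd(1,y)$. If no flat edge follows $y$, then $d(y,x)\le m$. Otherwise, let the next flat edge lie in $Q$ and start at $o$, so that $d(y,o)\le m$.

On a path in $\Omega$ from $1$ to $x$, let $x'$ be the first vertex such that $\gamma_{x'}$ has a $Q$-edge, say from $o'$ to $y'$. The geodesic to the preceding vertex has none, so Lemma \ref{fine}(1) gives $d(o',y')=O(1)$. It also gives $d(o,o')=O(1)$. Both $o$ and $o'$ are points of $Q$ closest to $1$ in $\hG$, so $\hd(1,y')>\hd(1,y)$. The induction hypothesis applies to $y'$, and the assertion follows for $y$.

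By \eqref{Phi}, we now have $|\Phi|\le R+O(1)$ at all vertices of $\gamma_x$. So its flat edges have displacement at most $2R+O(1)$ in absolute value.
\end{proof}

Take $M'$ from Claim \ref{nosep} for this $V_m(M)$. Paths from $p$ along a flat $Q\ni p$ avoid $B$. By Lemma \ref{fine}(2), they reach points outside $V_m(M')$, namely those where $\lambda_Q$ is very large. The same holds for $q$. Hence $p$ and $q$ lie in the same component $Z$ of $\Gamma\setminus\Omega$.

Let $u'$ be the subpath of $u$ from the last vertex in $Z$ before $u_0$ to the first vertex in $Z$ after $u_0$. Let $\Pi$ be the set of edges from $Z$ to $\Omega$. The first and last edges $e_1,e_2$ of $u'$ lie in $\Pi$. Closing up $u'$ inside $Z$ gives a closed path that meets $\Pi$ only in $e_1$ and $e_2$.

Following \cite{Ti07}, let $\Pi_1\subset\Pi$ be the set of edges connected to $e_1$ by a chain of closed paths of length at most $\ell$, in which consecutive members share an edge of $\Pi$. Every closed path of length at most $\ell$ crosses $\Pi_1$ an even number of times. By Lemma \ref{cycles}, so does every closed path, and hence $e_2\in\Pi_1$. We can therefore close up $u'$ by a path $v$ that stays within distance $\ell$ of the vertices of $Z$ adjacent to $\Omega$. Such a vertex either lies outside $B$ or has $R<|\Phi|\le R+O(1)$. Thus
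\begin{equation}\label{level}
\Phi(x)=\pm R+O(1)\qquad\text{for every vertex $x$ of $v$ with }\hd(1,x)\le m-\ell.
\end{equation}

Consider a derivation of the loop $u'v$. Mark one letter in each of the $2h$ segments of $u_0$, and choose a node with between $h/\rho$ and $h$ marks inside. The cut points divide $u_0$ into at most $2k+1$ pieces. So there are a piece inside and a piece outside that each contain at least $h/(\rho(2k+1))$ marks. Let $\mathcal C$ be the family of cut points on $u_0$ between these two pieces, counted with multiplicity. Then $|\mathcal C|$ is odd. Since $u$ follows a geodesic of $\hG$ and $h$ is large, every other cut point on $u'$ is at $\hd$-distance more than $\kappa$ from $\mathcal C$.

Write $\xi$ as a sum of at most $\kappa$ basic chains, using Lemma \ref{cuts}. Let $U$ be the smallest set of vertices that contains $\mathcal C$, and contains the support of each of these chains that it meets. Every point of $U$ is within $\hd$-distance $\kappa$ of $\mathcal C$, and so within $\hd$-distance $m-\ell$ of $1$. The restriction $\xi|_U$ is a sum of at most $\kappa$ basic chains supported in $U$. Therefore its coefficients sum to zero, and $\Phi(\xi|_U)=O(1)$.

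The first fact shows that $U$ contains an even number of cut points. Those on $u'$ are exactly the members of $\mathcal C$, so an odd number lie on $v$. By \eqref{level}, $\Phi(\xi|_U)$ is an odd multiple of $R$, up to $O(1)$. For large $R$ this contradicts the second fact, and the theorem is proved.
\end{proof}

We close with some consequences. Parts (2) and (3) settle the conjectures and the question from \cite{GKS18} on right-angled Artin groups and on surface groups.

\begin{corollary}
\begin{enumerate}
\item A finitely generated linear group in characteristic zero has multiple context-free word problem if and only if it is virtually a free product of free abelian groups.
\item A right-angled Artin group has multiple context-free word problem if and only if its graph is a disjoint union of cliques. In particular, $W(F_2\times\Z)$ is not multiple context-free.
\item A virtually torsion-free hyperbolic group has multiple context-free word problem if and only if it is virtually free. In particular, no closed hyperbolic surface group has multiple context-free word problem.
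\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Selberg's lemma. The group $F_2\times\Z$ is torsion-free, one-ended and not virtually abelian, so it is excluded. It embeds in every right-angled Artin group whose graph is not a disjoint union of cliques, which gives (2). Part (3) holds because hyperbolic groups do not contain $\Z^2$.
\end{proof}

\end{document}
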